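# Grothendieck's standard conjectures for Fermat varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the standard conjecture of Hodge type, and the equality of numerical and homological equivalence, for all smooth Fermat hypersurfaces and all abelian varieties of Fermat type in every positive characteristic. We also prove Voevodsky's nilpotence conjecture for their products. Neither the Hodge conjecture nor the Tate conjecture is assumed.

## 1. Introduction

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field, and let $\eta$ be an ample class. Cycles have rational coefficients. We consider three conjectures.

- **D(X)** (Grothendieck). Numerical and homological equivalence agree on $X$.
- **I(X, η)** (Grothendieck's conjecture of Hodge type). Let $Z$ be a numerically nontrivial cycle of codimension $r\le d/2$ such that $Z\cdot\eta^{d-2r+1}$ is numerically trivial. Then $(-1)^r\deg(Z^2\cdot\eta^{d-2r})>0$.
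- **V(X)** (Voevodsky). Every numerically trivial cycle $Z$ is *tensor nilpotent*: $Z\times\dots\times Z$ is rationally equivalent to zero on some power of $X$.

By the Künneth formula, V implies D for every Weil cohomology. Given D, statement I is equivalent to Grothendieck's cohomological formulation.

Let $X_m^n$ be the Fermat hypersurface $x_0^m+\dots+x_{n+1}^m=0$, with $m$ prime to the characteristic. An abelian variety is *of Fermat type* if it is isogenous to an abelian subvariety of a power of some $\operatorname{Jac}(X_m^1)$.

**Theorem A.** *Over an algebraically closed field of characteristic $p>0$:*

1. *V(X), and hence D(X) for every Weil cohomology, holds for every product $X$ of Fermat hypersurfaces and abelian varieties of Fermat type.*
2. *I(X, η) holds for every Fermat hypersurface and every abelian variety of Fermat type, with any ample class $\eta$.*
3. *I(X, η) holds for every product of Fermat hypersurfaces, with $\eta$ any positive combination of the hyperplane classes of the factors.*

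The Lefschetz and Künneth standard conjectures are classical for these varieties [Kl]. So **all the standard conjectures hold for Fermat hypersurfaces and for abelian varieties of Fermat type**.

### Previous results

This account is from memory, as I could not search the literature.

*Conjecture I* follows from Hodge theory in characteristic zero. In characteristic $p$, the main results I know are these.

- Segre and Grothendieck proved it for surfaces.
- Milne [M2] proved it for classes generated by divisors on abelian varieties. He also deduced it for all abelian varieties from the Hodge conjecture for *all* CM abelian varieties.
- Ancona [An] proved it for abelian fourfolds, through a theorem on motives of rank two. Ancona and Marmora obtained congruences for the signature in higher rank.
- Ito, Ito and Koshikawa treated self-products of K3 surfaces.
- Koshikawa treated squares of simple abelian varieties of prime dimension over finite fields. Agugliaro treated their powers, powers of abelian threefolds, and further examples under conditions on the Frobenius eigenvalues.

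*Conjecture D* for an abelian variety over a finite field was proved by Clozel [C] for $\ell$-adic cohomology, with $\ell$ in a set of primes of positive density.

*Conjecture V* is known for abelian threefolds (Kahn–Sebastian) and for one-cycles on products of curves (Sebastian). For varieties of abelian type over finite fields, it follows from the Tate conjecture [Ka].

For Fermat varieties, the Hodge and Tate conjectures are known under conditions on $m,n,p$ (Tate, Shioda–Katsura, Shioda, Ran, Aoki and others). This gives special cases of Theorem A, for example when $-1$ is a power of $p$ modulo $m$, or when $m$ is prime and $p\equiv1 \pmod m$. What is new in Theorem A is that it is unconditional and has no restriction on degree, dimension or characteristic. It does not settle the Hodge or Tate conjecture.

### Method and credit

Gallese, Goodson and Lombardo [GGL] turn equations of a Mumford–Tate group into tensor monomials. They transport these to Fermat hypersurfaces by concatenating characters, and reduce a multiple of each character to the reflection and multiplication relations of the Gamma function. They use this to compute fields of definition.

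We apply the same steps to motives. They show that every Hodge monomial has an algebraic *tensor power* (§3), a fact also implicit in Aoki's work [Ao]. Combined with a Frobenius norm, this gives V (§4).

An even tensor power destroys the sign of an intersection number, so conjecture I needs a further argument, which is the main new step (§5). We compare a cycle in characteristic $p$ with a Hodge class on an auxiliary abelian variety. The ratio is a family of $\ell$-adic numbers, and we show that some power of it is a single algebraic number. Chebotarev's theorem then determines the sign.

The use of auxiliary CM varieties is inspired by Milne [M1, M2]. Primes whose Frobenius is complex conjugation were used by Clozel [C].

## 2. Lines in the cohomology of CM abelian varieties

### 2.1. Motives

We use contravariant Chow motives, with Lefschetz motive $\mathbb L$ and $CH^j(M)=\operatorname{Hom}(\mathbb L^j,M)$. We quote the following facts, which remain true with coefficients in a number field.

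**(M1)** An abelian variety $B$ has a summand $h^1(B)$ of $h(B)$, additive and functorial in $B$ up to isogeny, with $h(B)=\bigoplus_i\operatorname{Sym}^i h^1(B)$ [Kü]. For a curve $C$, one has $h(C)=1\oplus h^1(\operatorname{Jac}C)\oplus\mathbb L$.

**(M2)** A summand of $h(B)$ with zero cohomology is zero [Ki].

**(M3)** Over $\overline{\mathbb Q}$, the homological motives generated by abelian varieties form a semisimple abelian category [L, J].

**(M4)** Tensor nilpotent cycles are stable under sums and correspondences. They include all algebraically trivial cycles (Voevodsky [V], Voisin).

Let $\langle B\rangle$ be the class of Chow motives obtained from $h^1(B)$ and $\mathbb L^{\pm1}$ by sums, tensor products and summands.

### 2.2. Coefficients

Fix $\overline{\mathbb Q}\subset\mathbb C$ and a place $w$ above $p$, with residue field $\mathbb F$. A subscript $0$ denotes good reduction at $w$. Specialization of cycles respects correspondences and $\ell$-adic classes.

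A *CM triple* consists of:

- an abelian variety $B/\overline{\mathbb Q}$;
- a product of CM fields $R\subset\operatorname{End}^0(B)$ of dimension $2\dim B$;
- an ample class $\lambda$ whose Rosati involution is complex conjugation on $R$.

We denote the triple simply by $B$. It has good reduction at $w$, by Serre–Tate.

Fix a CM triple $A$. Choose a Galois CM field $E\subset\overline{\mathbb Q}$ that splits its algebra and contains an imaginary quadratic field in which $p$ splits. Put $G=\operatorname{Gal}(E/\mathbb Q)$, and let $\Delta\subset G$ be the decomposition group of $w$. Complex conjugation $\iota$ is central in $G$, and
$$\iota\notin\Delta .$$
All triples below are split by $E$. In §§2–5, motives and cycles have coefficients in $E$. A bar denotes the action of $\iota$ on coefficients.

Put $\mathcal E=E\otimes_{\mathbb Q}\prod_{\ell\ne p}\mathbb Q_\ell$. This is a reduced ring containing $E$ diagonally. For $X$ with good reduction, put
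$$\mathcal H(X)=H^*(X(\mathbb C),E)\otimes_E\mathcal E .$$
We identify this with the product over $\ell\neq p$ of the étale cohomologies of $X$, or of $X_0$, tensored with $E$. Tate twists are trivialized by the roots of unity $e^{2\pi i/N}$ and their reductions.

We call an element of $\mathcal H(X)$:

- *Betti* if it lies in $H^*(X(\mathbb C),E)$;
- *Hodge* if it is an $E$-linear combination of rational Hodge classes;
- *algebraic mod $p$* if it is the class of a cycle on $X_0$, the same cycle for all $\ell$.

The class of a cycle on $X$ has all three properties.

### 2.3. Lines

Each homomorphism $\rho:R\to E$ cuts out a summand $h^1(B)_\rho$ with one-dimensional cohomology. A *line of weight $n$* is a motive presented as
$$L=h^1(B_1)_{\rho_1}\otimes\dots\otimes h^1(B_n)_{\rho_n}\subset h(B_1\times\dots\times B_n).$$
Write $H(L)$ for its Betti realization, $\mathcal H(L)=H(L)\otimes_E\mathcal E$, and $L_0$ for its reduction. Replacing each $\rho_j$ by $\bar\rho_j$ gives a line $\bar L$.

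For $s\in G$, apply $s$ to the coefficients of a generator of $H(L)$. The result has a pure Hodge type $(a,b)$, and we put $t_L(s)=a-b$. We call $t_L$ the *type* of $L$. It is additive in tensor products, and
$$t_L(\iota s)=t_{\bar L}(s)=-t_L(s),\qquad t_L(s)\equiv n\pmod 2.$$
Every CM type of $E$ is realized by a CM triple. So every function $t:G\to\{\pm1\}$ with $t(\iota s)=-t(s)$ is the type of a line of weight one.

We call $L$ a *Hodge line* if $t_L=0$. In that case $H(L)$ consists of Hodge classes. We call $L$ a *Tate line* if its weight is even and
$$\sum_{\delta\in\Delta}t_L(\delta s)=0\qquad\text{for all }s\in G.$$

On $H^1(B)$ put $\psi(x,y)=\int x\,y\,\lambda^{\dim B-1}$. On $\bigotimes_jH^1(B_j)$ let $\psi$ be the product of these forms, and put
$$Q(x)=\psi(x,\bar x).$$
Then $Q(x\otimes y)=Q(x)Q(y)$, and $Q(ux)=u\bar u\,Q(x)$ for $u\in\mathcal E$. By the Rosati condition, distinct lines in $\bigotimes_j H^1(B_j)$ are orthogonal for $\psi(x,\bar y)$. Riemann's bilinear relations give
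$$i^{\,t_L(1)}Q(b)>0\qquad\text{for }0\ne b\in H(L).\tag{1}$$
Up to a sign depending only on $n$, the form $\psi(x,y)$ equals $\int x\,y\prod_j\lambda_j^{\dim B_j-1}$. On cycle classes it is therefore an intersection number:
$$\psi(x,y)\in E\qquad\text{if $x$ and $y$ are algebraic mod $p$.}\tag{2}$$

### 2.4. Galois conjugation

Let $W$ be the Weil group at $w$. It consists of the elements $\gamma$ of the decomposition group in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ that act on $\mathbb F$ by $x\mapsto x^{p^{\deg\gamma}}$ for some integer $\deg\gamma$. It surjects onto $\Delta$.

Conjugating the triples of $L$ by $\gamma$, and keeping the $\rho_j$, gives a line $\gamma L$. Considering the action of the CM algebras on holomorphic differentials gives
$$t_{\gamma L}(s)=t_L(\gamma^{-1}s).$$
Transport of structure in étale cohomology gives $\mathcal E$-linear ring isomorphisms $\theta_\gamma:\mathcal H(X)\to\mathcal H(\gamma X)$. They commute with the bar, satisfy $\theta_\gamma\theta_\tau=\theta_{\gamma\tau}$, and send $\mathcal H(L)$ to $\mathcal H(\gamma L)$. We need four further facts.

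**(G1)** The $\ell$-adic cyclotomic character sends $\gamma$ to $p^{\deg\gamma}$ for every $\ell\ne p$. Hence $\theta_\gamma[Z]=p^{-r\deg\gamma}[\gamma Z]$ for a cycle $Z$ of codimension $r$ on $X$ or $X_0$. In particular, $\theta_\gamma$ preserves classes that are algebraic mod $p$. Applying the formula to polarizations and to points gives, in weight $n$,
$$Q(\theta_\gamma x)=p^{-n\deg\gamma}Q(x).$$

**(G2)** On abelian varieties, $\theta_\gamma$ sends Hodge classes to Hodge classes. This follows from Deligne's theorem that such classes are absolutely Hodge [D, Theorem 2.11], since the twisting factor $p^{-r\deg\gamma}$ is rational.

**(G3)** We have $(\gamma L)_0\cong L_0$. Indeed, $(\gamma B)_0$ is a Frobenius twist of $B_0$, and relative Frobenius is an $R$-equivariant isogeny.

**(G4)** Suppose the triples of $L$ are defined, with good reduction at $w$, over a number field $K$ with residue field $\mathbb F_q$. The $q$-Frobenius of each reduction lies in its CM algebra. So Frobenius acts on $L_0$ by a scalar $\pi_L\in E^\times$. Each element $\kappa$ of $W_K=W\cap\operatorname{Gal}(\overline{\mathbb Q}/K)$ acts on $\mathcal H(L)$, through $\theta_\kappa$, by an integer power of $\pi_L$. The Shimura–Taniyama formula [T, Lemme 5] reads
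$$\frac{\operatorname{ord}_w(s\pi_L)}{\operatorname{ord}_w(q)}=\frac n2+\frac1{2|\Delta|}\sum_{\delta\in\Delta}t_L(\delta s).\tag{3}$$

### 2.5. A general criterion

An *$A$-line* is a line all of whose triples are Galois conjugates of $A$. Consider the following property of $A$.

> **(T)** For every Hodge $A$-line $L$ there is $e\ge1$ such that $H(L^{\otimes e})$ is spanned by the class of an algebraic cycle over $\overline{\mathbb Q}$.

This does not depend on $E$, because the span of the cycle classes is defined over $\mathbb Q$. It follows from the Hodge conjecture for products of conjugates of $A$.

**Theorem B.** *Suppose that $A$ satisfies* (T). *Then:*

*(a) V(Y) holds for every $Y/\mathbb F$ with $h(Y)\in\langle A_0\rangle$.*

*(b) I$(X_0,\eta_0)$ holds for every polarized variety $(X,\eta)$ over $\overline{\mathbb Q}$ that has good polarized reduction and satisfies $h(X)\in\langle A\rangle$.*

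*(c) I(B, η) holds for every abelian variety $B/\mathbb F$ isogenous to an abelian subvariety of a power of $A_0$, and every ample class $\eta$.*

Unlike Milne's hypothesis, (T) concerns only one variety and its conjugates, and it asks only for tensor powers to be algebraic. This is what allows us to verify it.

## 3. Fermat Jacobians satisfy (T)

Let $m\ge3$ and $J=\operatorname{Jac}(X_m^1)$ over $\overline{\mathbb Q}$. In this section, isomorphisms of motives are taken modulo homological equivalence. We recall the following from [S, SK]; see also [GGL, §5].

The group $\mu_m^{n+2}/\mu_m$ acts on $X_m^n$. Let $n\geq1$, and let $\mathbf a=(a_0,\dots,a_{n+1})$ be a tuple of nonzero residues modulo $m$ with sum zero. The corresponding character cuts out a motive $M(\mathbf a)$ with one-dimensional cohomology, in degree $n$.

For $n=1$ these motives sum to $h^1(J)$. Their Hodge type is $(1,0)$ or $(0,1)$ according as the sum of fractional parts $\sum_j\{a_j/m\}$ is $1$ or $2$.

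Concatenation of tuples satisfies
$$M(\mathbf a*\mathbf b)\cong M(\mathbf a)\otimes M(\mathbf b)\otimes\mathbb L.\tag{4}$$

For $n\geq2$, the blow-up of $X_m^{n-1}\times X_m^1$ along $X_m^{n-2}\times X_m^0$ maps onto $X_m^n$. By induction and the blow-up formula, the Chow motive $h(X_m^n)$ lies in $\langle J\rangle$.

The image of the group algebra and the canonical polarization make $J$ a CM triple, which is isomorphic to all its conjugates. So the $J$-lines are the tensor products of motives $M(a_0,a_1,a_2)$.

Let $\Pi$ be the group, under $\otimes$, of isomorphism classes of homological motives in $\langle J\rangle$ with one-dimensional cohomology, modulo powers of $\mathbb L$. By (M3), a nonzero morphism between such motives is an isomorphism. Define $g:\mathbb Z/m\to\Pi\otimes\mathbb Q$ by $g(0)=0$ and
$$g(a)=\tfrac1m\,[M(a,\dots,a)]\qquad(a\ne0,\ m\text{ entries}).$$
Poincaré duality gives $g(-a)=-g(a)$. Concatenating $m$ copies of $\mathbf a$, permuting coordinates and applying (4) gives
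$$[M(\mathbf a)]=\sum_jg(a_j).\tag{5}$$

The next lemma is the motivic form of Gauss's multiplication formula. Versions of it are due to Aoki, Terasoma and Otsubo–Yamazaki. We include a proof by symmetric products, a method also used by Schoen.

**Lemma 1.** *For $d\mid m$ and $a\in\mathbb Z/m$, we have $\sum_{dt=0}g(a+t)=g(da)$.*

*Proof.* The case $d=1$ is trivial. If $da=0$, both sides vanish because $g$ is odd. So assume $d\ge2$ and $da\ne0$, and put $n=d-1$.

Let $Y$ be the smooth projective model of $u^d+v^m=1$, a quotient of $X_m^1$. Let $\mu_m$ act on $v$. The eigenspace $H^*(Y)_a$ for the character $\zeta\mapsto\zeta^a$ is the cohomology of
$$\bigoplus_{dt=0,\ t\ne0}M(t,a,-t-a).$$
It has dimension $n$ and lies in degree one.

Let $Y^\circ$ be the part of the affine curve where $v\ne0$. The removed points have stabilizer $\mu_m$ or $\mu_{m/d}$, and our character is nontrivial on both. Hence $H^*(Y^\circ)_a=H^*(Y)_a$.

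With indices $\omega\in\mu_d$, put
$$U=\Big\{(z_\omega)\in\mathbb G_m^d:\sum z_\omega^m=d\Big\},\qquad U'=\Big\{((p_\omega),y)\in\mathbb G_m^{d+1}:\sum p_\omega=d,\ \prod p_\omega=y^m\Big\}.$$
After rescaling coordinates, $U$ is the complement of the coordinate hyperplanes in $X_m^n$. The map $\pi:U\to U'$ given by $p_\omega=z_\omega^m$ and $y=\prod z_\omega$ is the étale quotient by the kernel of the product map $\mu_m^d\to\mu_m$.

Define $f:(Y^\circ)^n\to U'$ by
$$p_\omega=\prod_{j=1}^n(1-\omega u_j),\qquad y=\prod_{j=1}^nv_j .$$
The equations of $U'$ hold because $n<d$ and $\prod_\omega(1-\omega u)=1-u^d$. By Fourier inversion, the $p_\omega$ are affine coordinates equivalent to the elementary symmetric functions of the $u_j$. Thus $f$ is a finite surjective map of smooth varieties, and $f^*$ is injective on cohomology.

Let $\xi$ generate the cohomology of $M(a,\dots,a,-da)$, where $a$ occurs $d$ times. By Mayer–Vietoris, every character in the homology of $X_m^n\setminus U$ is trivial on some coordinate copy of $\mu_m$. Hence $\xi|_U\ne0$. This class is invariant under the covering group of $\pi$, so $\xi|_U=\pi^*\xi'$ with $\xi'\neq0$.

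The nonzero class $f^*\xi'$ lies in $H^1(Y)_a^{\otimes n}$. It is invariant under permutations of the factors of $Y^n$, so it is an alternating tensor. Since $\dim H^1(Y)_a=n$, its component in $\bigotimes_tM(t,a,-t-a)$ is nonzero.

The fibre product $(Y^\circ)^n\times_{U'}U$ is finite over $(Y^\circ)^n$. Its closure in $Y^n\times X_m^n$ is therefore a correspondence sending $\xi$ to a class that restricts to $\deg(\pi)f^*\xi'$. We obtain a nonzero morphism, and hence an isomorphism,
$$M(a,\dots,a,-da)\cong\bigotimes_{dt=0,\ t\ne0}M(t,a,-t-a).$$
By (5) and the oddness of $g$,
$$d\,g(a)-g(da)=(d-1)g(a)-\sum_{dt=0,\ t\ne0}g(a+t).$$
This is the assertion. ∎

**Proposition 2.** *$J$ satisfies* (T).

*Proof.* Let $L$ be a Hodge $J$-line, and let $a_1,\dots,a_N$ be the concatenation of its characters. The Hodge condition says that
$$\sum_j\{sa_j/m\}=N/2\qquad\text{for all }s\in(\mathbb Z/m)^\times .$$
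The theorem of Koblitz and Ogus [KO] (see [GGL, §6.3]) states that, under this condition, the formal sum $\sum_j[a_j]$ is a rational linear combination of elements
$$[a]+[-a]\qquad\text{and}\qquad\sum_{dt=0}[a+t]-[da]\quad(d\mid m).$$
The function $g$ kills all of these. By (5), $[L]=0$ in $\Pi\otimes\mathbb Q$. So some positive power of $L$ is isomorphic to a power of $\mathbb L$, and its cohomology is spanned by a cycle class. ∎

## 4. Nilpotence

In §§4–6, $A$ is any CM triple satisfying (T).

Let $K\supset E$ be a finite Galois extension of $\mathbb Q$, and let $\Sigma$ be a set of representatives for the finite group $W/W_K$. For a line $L$ and $x\in\mathcal H(L)$, define
$$\operatorname{Nm}L=\bigotimes_{\gamma\in\Sigma}\gamma L,\qquad \operatorname{Nm}x=\bigotimes_{\gamma\in\Sigma}\theta_\gamma x .$$
The type of $\operatorname{Nm}L$ at $s$ is a multiple of $\sum_{\delta\in\Delta}t_L(\delta s)$. So *the norm of a Tate line is a Hodge line*.

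**Lemma 3.** *If $CH^j(L_0)\ne0$, then $L$ is a Tate line of weight $2j$.*

*Proof.* Take $0\ne Z\in CH^j(L_0)$. Choose the field in (G4) so large that $Z$ is defined over $\mathbb F_q$. Pullback by Frobenius multiplies $Z$ by $q^j$, and also by $\pi_L$. Thus $\pi_L=q^j$.

Adding (3) for $s$ and for $\iota s$ gives $n=2j$. Then (3) says that $L$ is a Tate line. ∎

**Proof of Theorem B(a).** With coefficients in $E$, the motive $h(Y)$ is a summand of a sum of Tate twists of reductions of $A$-lines. By (M4), it suffices to treat a nonzero numerically trivial $Z\in CH^j(L_0)$, where $L$ is an $A$-line.

By Lemma 3, $\operatorname{Nm}L$ is a Hodge $A$-line. By (T), some $M=(\operatorname{Nm}L)^{\otimes e}$ has its cohomology spanned by a cycle class $\sigma$. Put $N=e|\Sigma|$. By (1), $Q(\sigma)\ne0$.

After specialization, $\sigma$ and $\psi(\,\cdot\,,\bar\sigma)/Q(\sigma)$ define morphisms of Chow motives
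$$\mathbb L^{jN}\to M_0\to\mathbb L^{jN}$$
whose composite is the identity. The complementary summand of $M_0$ has no cohomology, so it vanishes by (M2). Using (G3), we get
$$L_0^{\otimes N}\cong M_0\cong\mathbb L^{jN}.$$
Thus $Z^{\otimes N}$ is a numerically trivial element of $\operatorname{End}(\mathbb L^{jN})=E$. Hence it is zero. ∎

## 5. Positivity

**Lemma 4.** *Let $0\ne u\in\mathcal E$. Suppose that $u\bar u\in E$ and that $u^N\in E$ for some $N\ge1$. Then $u\bar u$ is a positive real number.*

*Proof.* Put $a=u^N$. It is nonzero because $\mathcal E$ is reduced. Let $F\subset\mathbb C$ be a finite Galois extension of $\mathbb Q$ containing $E$ and all $N$-th roots of $a$.

By Chebotarev's theorem, there is an unramified prime $\mathfrak l$ of $F$, above some $\ell\ne p$, whose Frobenius is complex conjugation. Complex conjugation then extends to a $\mathbb Q_\ell$-automorphism of $F_{\mathfrak l}$. The $E$-algebra homomorphism
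$$\mathcal E\to E\otimes\mathbb Q_\ell\to F_{\mathfrak l}$$
carries the bar to this automorphism.

The image $\beta$ of $u$ is a root of $T^N-a$, which splits in $F$. So $\beta\in F^\times$. Since $u\bar u$ lies in $E$, it equals its image, which is $\beta\bar\beta=|\beta|^2>0$. ∎

**Lemma 5.** *Let $L$ be a Tate line. There are lines $N_1,\dots,N_k$ of weight two and elements $\tau_1,\dots,\tau_k\in W$ such that*
$$L'=L\otimes\bigotimes_j\big(\bar N_j\otimes\tau_jN_j\big)$$
*is a Hodge line.*

*Proof.* For $s\in G$, let $\epsilon_s$ be the function equal to $2$ at $s$, to $-2$ at $\iota s$, and to $0$ elsewhere. It is the sum of two types of weight one that agree at $s$ and $\iota s$ and are opposite elsewhere. So it is the type of a line of weight two.

Since $\iota\notin\Delta$, we can write $G=S\sqcup\iota S$ with $S$ a union of cosets $\Delta s$. Then
$$t_L=\sum_{s\in S}\tfrac12t_L(s)\,\epsilon_s .$$
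The coefficients are integers, and they sum to zero on each coset. Hence $t_L$ is a sum of functions $\epsilon_s-\epsilon_{\delta s}$ with $\delta\in\Delta$.

For each such term, take a line $N_j$ of type $\epsilon_s$ and a lift $\tau_j\in W$ of $\delta$. Then $\bar N_j\otimes\tau_jN_j$ has type $\epsilon_{\delta s}-\epsilon_s$, which cancels that term. ∎

The $N_j$ need not be $A$-lines. We will not need any algebraicity statement for $L'$.

**Proposition 6.** *Let $L$ be an $A$-line, and let $0\ne z\in\mathcal H(L)$ be algebraic mod $p$. Then $Q(z)$ is a positive real number.*

*Proof.* By (2), $Q(z)\in E$. By Lemma 3, $L$ is a Tate line. Take $N_j,\tau_j,L'$ as in Lemma 5, and choose generators $b_j\in H(N_j)$ and $h\in H(L')$. Put
$$\phi_j=\bar b_j\otimes\theta_{\tau_j}b_j .$$
This generates the free $\mathcal E$-module $\mathcal H(\bar N_j\otimes\tau_jN_j)$. So there is a nonzero $u\in\mathcal E$ with
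$$z\otimes\phi_1\otimes\dots\otimes\phi_k=u\,h.\tag{6}$$

By (1) and (G1),
$$Q(h)>0,\qquad Q(\phi_j)=p^{-2\deg\tau_j}\,|Q(b_j)|^2>0 .$$
Applying $Q$ to (6) gives
$$Q(z)\prod_jQ(\phi_j)=u\bar u\,Q(h).$$
Thus $u\bar u$ lies in $E$ and is a positive multiple of $Q(z)$. By Lemma 4, it remains to show that some positive power of $u$ lies in $E$.

Form norms using a field $K$ so large that (G4) applies to every $N_j$.

*Step 1: $\operatorname{Nm}h$ is a nonzero Betti class.* The class $h$ is Hodge, so this follows from (G2).

*Step 2: each $\operatorname{Nm}\phi_j$ is Betti.* Drop the index $j$. For $\gamma\in\Sigma$, write $\gamma\tau=\gamma'\kappa$ with $\gamma'\in\Sigma$ and $\kappa\in W_K$. Since $W_K$ is normal in $W$, the map $\gamma\mapsto\gamma'$ permutes $\Sigma$. By (G4),
$$\theta_{\gamma\tau}b=\theta_{\gamma'}\theta_\kappa b\in E^\times\cdot\theta_{\gamma'}b .$$
After reordering factors, $\operatorname{Nm}\phi=\bigotimes_\gamma(\theta_\gamma\bar b\otimes\theta_{\gamma\tau}b)$ is therefore an $E^\times$-multiple of
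$$\bigotimes_{\gamma\in\Sigma}\theta_\gamma(\bar b\otimes b).$$
The class $\bar b\otimes b$ is Hodge, so this product is Betti by (G2).

*Step 3: a tensor power of $\operatorname{Nm}z$ is Betti.* The line $\operatorname{Nm}L$ is a Hodge $A$-line. By (T), for some $e\geq 1$ the space $H((\operatorname{Nm}L)^{\otimes e})$ is spanned by a cycle class $\sigma$. Write
$$(\operatorname{Nm}z)^{\otimes e}=v\,\sigma,\qquad v\in\mathcal E .$$
The left side is algebraic mod $p$ by (G1), and so is $\bar\sigma$. Pairing with $\bar\sigma$ and using (2) gives $v\,Q(\sigma)\in E$. Since $Q(\sigma)\in E^\times$ by (1), we get $v\in E$.

Now take the norm of (6), and then its $e$-th tensor power. By Steps 2 and 3, the left side becomes a Betti class. The right side becomes $u^{e|\Sigma|}(\operatorname{Nm}h)^{\otimes e}$. By Step 1, it follows that $u^{e|\Sigma|}\in E$. ∎

**Corollary 7.** *If $z\ne0$ is the class of a cycle with rational coefficients on $h^1(A_0)^{\otimes2r}$, then $\psi(z,z)>0$.*

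*Proof.* The components of $z$ along the lines are algebraic mod $p$ and mutually orthogonal. Apply Proposition 6 to each nonzero component, and use $\bar z=z$. ∎

## 6. From lines to varieties

**Proof of Theorem B(b).** Put $d=\dim X$. Let $P\subset H^{2r}(X(\mathbb C),E)$ be the primitive part, with the Hermitian form
$$S(x,y)=(-1)^r\int x\,\bar y\,\eta^{d-2r}.$$
The Künneth projectors are algebraic for motives in $\langle A\rangle$. By (M3), the kernel $P$ of $\eta^{d-2r+1}$ is then the realization of a homological submotive of $h(X)$, and this submotive is a sum of Tate twists of $A$-lines.

Each such summand is spanned by a primitive vector of pure Hodge type. By the Hodge–Riemann relations, $S$ is nonzero on it. Its orthogonal complement is the kernel of a morphism of motives, so it is again a submotive. By induction we obtain an orthogonal decomposition
$$P=\bigoplus_jf_j\big(H(L_j)\big).$$
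Here the $L_j$ are $A$-lines, and both the inclusions $f_j$ and the projections $g_j:P\to H(L_j)$ are induced by algebraic correspondences.

Let $b$ generate $H(L_j)$. The Hodge–Riemann relations give
$$i^{\,t_{L_j}(1)}S(f_jb,f_jb)>0.$$
Comparing with (1), we find a positive real $c_j\in E$ such that $S(f_jx,f_jx)=c_jQ(x)$ for all $x\in\mathcal H(L_j)$.

Let $Z$ be a cycle on $X_0$ as in conjecture I, with class $z\neq0$. Specialization gives $h(X_0)\in\langle A_0\rangle$, so part (a) gives D$(X_0)$ for every $\ell\ne p$. Therefore $z\in P\otimes_E\mathcal E$.

The classes $g_jz$ are algebraic mod $p$, and they are not all zero. By Proposition 6,
$$(-1)^r\deg(Z^2\eta_0^{d-2r})=S(z,z)=\sum_jc_jQ(g_jz)>0 .\qquad∎$$

In part (c), neither the variety nor its polarization is assumed to lift.

**Proof of Theorem B(c).** Put $d=\dim B$ and fix $\ell\ne p$. On $H^1(B,\mathbb Q_\ell)$, let $\psi_\eta(x,y)=\int xy\,\eta^{d-1}$.

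*Step 1: reduction to tensors.* Let $\alpha:H^{2r}(B)=\bigwedge^{2r}H^1(B)\to H^1(B)^{\otimes2r}$ be antisymmetrization. It is algebraic, being pullback by the sum map $B^{2r}\to B$ followed by a Künneth projection. We claim that there is $c\in\mathbb Q_{>0}$ such that, for all primitive $x,y$,
$$(-1)^r\int xy\,\eta^{d-2r}=c\,\psi_\eta^{\otimes2r}(\alpha x,\alpha y).\tag{7}$$

Both sides are invariant under the symplectic group, which acts absolutely irreducibly on the primitive part. So it suffices to compare them on one pair.

Choose a basis with $\eta=\sum_je_j\wedge f_j$, and put $\nu=\deg(\eta^d)/d!>0$. Take $x=e_1\wedge\dots\wedge e_{2r}$ and $y=f_1\wedge\dots\wedge f_{2r}$. The left side of (7) equals $(d-2r)!\,\nu$, while
$$\psi_\eta^{\otimes2r}(\alpha x,\alpha y)=(2r)!\,\big((d-1)!\,\nu\big)^{2r}.$$
Both numbers are positive and rational, which proves (7).

*Step 2: comparison of polarizations.* We claim that there are homomorphisms $a_j:A_0\to B$ and numbers $c_j\in\mathbb Q_{>0}$ with
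$$\psi_\eta(x,y)=\sum_jc_j\,\psi(a_j^*x,a_j^*y).\tag{8}$$

Identify $H^1$ with the rational Tate module of the dual abelian variety. Up to one common sign convention, $\psi_\eta$ and $\psi$ are then the Weil pairings of ample rational classes $\hat\eta$ on $\hat B$ and $\hat\lambda$ on $\hat A_0$. There is a homomorphism with finite kernel from $\hat B$ to a power of $\hat A_0$. So some sum $\mu$ of pullbacks of $\hat\lambda$ is ample on $\hat B$.

Use $\mu$ to identify $\operatorname{NS}(\hat B)_{\mathbb Q}$ with the Rosati-symmetric elements of $\operatorname{End}^0(\hat B)$. Ample classes correspond to positive definite elements, and $x^*\mu$ corresponds to $x^\dagger x$ [Mu, §21].

Over $\mathbb R$, every positive definite element has the form $x^\dagger x$. So the classes $x^*\mu$, with $x\in\operatorname{End}^0(\hat B)$, are dense in the open cone of positive definite elements. Hence $\hat\eta$ lies in the interior of a simplex with such vertices, and its barycentric coordinates are positive rational numbers. Clearing denominators in the endomorphisms and dualizing gives (8).

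*Step 3: conclusion.* Let $Z$ be a cycle as in conjecture I, with $\ell$-adic class $z\ne0$. By (M1) and part (a), $z$ is primitive.

By (7) and (8), the number $(-1)^r\deg(Z^2\eta^{d-2r})$ is a combination, with positive coefficients, of the numbers $\psi(z_{\mathbf j},z_{\mathbf j})$, where
$$z_{\mathbf j}=(a_{j_1}^*\otimes\dots\otimes a_{j_{2r}}^*)(\alpha z).$$
These are classes of rational cycles on $h^1(A_0)^{\otimes2r}$. Since $\psi_\eta$ is nondegenerate, (8) shows that the $a_j^*$ are jointly injective. So some $z_{\mathbf j}$ is nonzero, and Corollary 7 completes the proof. ∎

## 7. Proof of Theorem A

We first reduce to the ground field $\mathbb F$. Fermat hypersurfaces are defined over $\mathbb F$. So are the abelian subvarieties of powers of Fermat Jacobians, since they are images of endomorphisms. Isogenies induce isomorphisms of Chow motives, preserve ampleness, and multiply intersection numbers by their positive degree.

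Over a larger algebraically closed field, spreading out shows that every cycle is algebraically equivalent to one defined over $\mathbb F$. Together with (M4), this reduces both V and I to the field $\mathbb F$.

Choose $m\ge3$ prime to $p$ and divisible by all the degrees that occur. For $m'\mid m$, the variety $X_m^n$ maps onto $X_{m'}^n$. Put $A=\operatorname{Jac}(X_m^1)$ over $\overline{\mathbb Q}$. By Proposition 2, $A$ satisfies (T).

By §3, the relevant products of Fermat hypersurfaces over $\overline{\mathbb Q}$ have motives in $\langle A\rangle$. They have good reduction, as do their hyperplane classes. Their reductions, and the relevant abelian varieties of Fermat type, have motives in $\langle A_0\rangle$.

Part 1 now follows from Theorem B(a), and part 3 from Theorem B(b). For abelian varieties, part 2 is Theorem B(c).

On a Fermat hypersurface of dimension at least three, the weak Lefschetz theorem shows that every ample class is numerically a positive multiple of the hyperplane class, so part 3 applies. In dimension at most two, conjecture I is trivial or is the Hodge index theorem. This proves part 2. ∎
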